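\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{theoremL}{Theorem}
\renewcommand{\thetheoremL}{\Alph{theoremL}}
\newtheorem{corollaryL}{Corollary}[theoremL]
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{claim}[lemma]{Claim}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\abs}[1]{\lvert #1\rvert}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mult}{Mult}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Poly}{Poly}
\DeclareMathOperator{\rot}{rot}

\begin{document}

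\title[Small cycles detect degeneration in every dimension]{Small cycles detect the degeneration of regular polynomial endomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k,d\geq 2$ be integers. We show that a regular polynomial endomorphism of $\C^k$ of degree $d$ cannot degenerate while its restriction to the hyperplane at infinity and its Jacobians at the fixed points of its $n$th iterate stay bounded. These data therefore define a finite morphism on moduli space. Any $n\geq 60k\log_2k$ works in all degrees, and any $n\geq 2k+3$ works in large degree. This extends Huguin's finiteness theorem for polynomials in one variable to every dimension, with a period independent of the degree. The main step is a lower bound for the Jacobians at periodic points in terms of the sum of the Lyapunov exponents, with an explicit error that is uniform under degeneration. It also holds for all endomorphisms of projective space. We derive it from the Milnor--Wood inequality.
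\end{abstract}

\maketitle

\section{Introduction}

Let $k,d\geq 2$ be integers. A polynomial map $f\colon\C^k\to\C^k$ of degree $d$ is \emph{regular} if its homogeneous part $F$ of degree $d$, called its \emph{leading part}, vanishes only at the origin. In that case $f$ extends to an endomorphism of $\PP^k$, whose restriction to the hyperplane at infinity is the endomorphism $f_\infty$ of $\PP^{k-1}$ induced by $F$. Affine conjugacy classes of such maps form an affine variety $\mathcal P_d^k$ over $\Q$. It lies over the moduli space $\mathcal M_d^{k-1}$ of endomorphisms of $\PP^{k-1}$ of degree $d$.

In one variable, Huguin~\cite{Hug24} proved that the multipliers of periods $1$ and $2$ define a finite morphism on the moduli space of polynomials, which is moreover birational onto its image. Finiteness means that these multipliers determine every polynomial up to finitely many choices, and that they detect every way of going to infinity. The periods involved do not grow with the degree. We prove that this phenomenon persists in every dimension.

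Write $f^n$ for the $n$th iterate of $f$, and $J_f=\det Df$. The map $f^n$ has $d^{kn}$ fixed points in $\C^k$, counted with multiplicity. Let $\Lambda_f^{(n)}$ be the multiset of values of $J_{f^n}$ at these points. Thus we record only the product of the $k$ multipliers at each point. Identifying a multiset with its elementary symmetric functions, we obtain a morphism
\[
\Mult^{(n)}\colon\mathcal P_d^k\to\mathcal M_d^{k-1}\times\A^{d^{kn}},\qquad [f]\mapsto\bigl([f_\infty],\Lambda_f^{(n)}\bigr).
\]

\begin{maintheorem}
Let $k,d\geq2$, and let $n$ be an integer such that
\begin{equation}\label{eq:period}
n\geq 60k\log_2k,\qquad\text{or}\qquad n\geq 2k+3\ \text{ and }\ d\geq(5k)^8.
\end{equation}
Then $\Mult^{(n)}$ is a finite morphism.
\end{maintheorem}

For instance, periods $1$ and $7$ suffice for maps of $\C^2$ of large degree.

\begin{remark}
The map at infinity cannot be omitted, since homogeneous lifts of flexible Latt\`es maps form families with constant multipliers. Fixed points never suffice: the maps $(x_1+x_1^d,\ x_2^d+tx_1,\ x_3^d,\dots,x_k^d)$ degenerate as $t\to\infty$, while their leading part and their multipliers at fixed points are constant. We do not know whether periods $1$ and $2$ suffice, or even whether the period must grow with $k$. We do not address birationality.
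\end{remark}

The Main Theorem follows from Theorem~\ref{thm:A}, which in turn rests on Theorem~\ref{thm:B}.

\subsection{Degeneration and multipliers at small cycles}

Write $f=F+\sum_{i<d}f_i$, with $f_i$ homogeneous of degree $i$, and let $\norm{f_i}$ be the maximum of its Euclidean norm on the unit sphere. With $f_{[a]}(x)=f(x+a)-a$, put
\[
\abs f=\max_{i<d}\norm{f_i}^{1/(d-i)},\qquad M_f=\inf_{a\in\C^k}\log^+\abs{f_{[a]}}.
\]
When $F$ stays in a compact set, $M_f$ measures degeneration, as the maximal escape rate does in one variable. Also put
\[
L_f^{(n)}=\frac1{nd^{kn}}\sum_{\lambda\in\Lambda_f^{(n)}}\log^+\abs\lambda .
\]

\begin{theoremL}\label{thm:A}
Let $n$ satisfy~\eqref{eq:period}, and let $\mathcal K$ be a compact set of regular homogeneous maps of $\C^k$ of degree $d$. There is a constant $B$ such that
\[
L_f^{(n)}\geq\tfrac14M_f-B
\]
for every $f$ with leading part in $\mathcal K$.
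\end{theoremL}

As in~\cite{Hug24}, finiteness over $\Q$ has consequences at the other places. Over an algebraically closed non-Archimedean field, we say that $f$ has \emph{potentially good reduction} if some affine conjugate has integral coefficients and a leading part whose resultant is a unit.

\begin{corollaryL}\label{cor:reduction}
Let $n$ satisfy~\eqref{eq:period}. There is a finite set $S$ of primes, depending on $k,d,n$, with the following property. Let $K$ be an algebraically closed non-Archimedean field of characteristic $0$ whose residue characteristic is not in $S$. A regular polynomial endomorphism $f$ of $K^k$ of degree $d$ has potentially good reduction if and only if $f_\infty$ does and $\abs\lambda\leq1$ for all $\lambda\in\Lambda_f^{(n)}$.
\end{corollaryL}

Let $h$ be the Weil height. We use the same letter for the heights on $\mathcal P_d^k$ and $\mathcal M_d^{k-1}$ given by fixed closed embeddings in affine spaces.

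\begin{corollaryL}\label{cor:height}
Let $n$ satisfy~\eqref{eq:period}. There is a constant $A$ such that
\[
h([f])\leq A\Bigl(1+h([f_\infty])+\max_{\lambda\in\Lambda_f^{(n)}}h(\lambda)\Bigr)\qquad\text{for all }[f]\in\mathcal P_d^k(\overline\Q).
\]
\end{corollaryL}

\subsection{Lyapunov exponents and cycles of a given period}

Let $L_f$ be the sum of the Lyapunov exponents of the equilibrium measure of $f$. For each fixed map, $L_f$ is the limit of averages over repelling cycles, by Berteloot, Dupont and Molino~\cite{BDM08}. Here we need the opposite regime, where the period is fixed and the map degenerates.

Call $R>0$ an \emph{admissible radius} for $f$ if
\begin{equation}\label{eq:admissible}
3^dR^{-1}\norm x^d\leq\norm{f(x)}\leq3^{-d}R\norm x^d\qquad\text{whenever }\norm x\geq R.
\end{equation}
All large $R$ are admissible, and~\eqref{eq:admissible} forces $R\geq3^d$. For integers $n,j\geq1$, set
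\[
E(n,j)=10\,nk^3d\,\bigl(d^{-j}+d^{(kj-n)/2}\bigr).
\]

\begin{theoremL}\label{thm:B}
Let $f$ be a regular polynomial endomorphism of $\C^k$ of degree $d$, with admissible radius $R$. Then, for all $n,j\geq1$,
\[
L_f^{(n)}\geq L_f-E(n,j)\log R .
\]
\end{theoremL}

For $j=\lceil n/(k+2)\rceil$, we have $E(n,j)=O_{k,d}(nd^{-n/(k+2)})$. The leading part is allowed to degenerate in Theorem~\ref{thm:B}, so the theorem also applies to all endomorphisms of projective space.

\begin{corollaryL}\label{cor:projective}
Let $\varphi$ be an endomorphism of $\PP^{k-1}(\C)$ of degree $d$, with homogeneous lift $F$ and sum of Lyapunov exponents $L_\varphi$. Let $\kappa$ be the ratio of the maximum of $\norm F$ on the unit sphere to its minimum there. For all $n,j\geq1$, the average of $\frac1n\log^+\abs{\det D\varphi^n}$ over the fixed points of $\varphi^n$, counted with multiplicity, is at least
\[
L_\varphi-E(n,j)\log\bigl(3^d\sqrt\kappa\bigr).
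\]
\end{corollaryL}

Let us describe the proof. Pluripotential theory shows that the solutions of $f^n(x)-x=y$, averaged over a very small sphere of vectors $y$, are well distributed. The difficulty is to pass to $y=0$, because the periodic points could form large clusters far from these solutions. We restrict $y$ to a line, so that $x$ moves on an algebraic curve. Over this curve, the factorization $f^n=f^j\circ f^{n-j}$ gives a bundle of punctured Riemann surfaces with a section. The Milnor--Wood inequality for this section shows that clusters are rare. This inequality is topological, so degeneration does not affect it. The resulting Proposition~\ref{prop:islands} takes the place of the two-islands lemma of~\cite{Hug24}.

\subsection{Known results}

For rational maps of $\PP^1$, McMullen~\cite{McM87} showed that the multipliers determine a conjugacy class up to finitely many choices, outside the flexible Latt\`es locus. Generic injectivity is due to Ji and Xie~\cite{JX23}, and Zhang~\cite{Zha26} obtained it with periods $1$ and $2$. Gauthier, Okuyama and Vigny~\cite{GOV20} proved a uniform two-sided approximation of the Lyapunov exponent by multipliers. Theorem~\ref{thm:B} extends its lower half to several variables, with a weaker rate, and we follow them in truncating logarithms. The blow-up of multipliers in families of rational maps was studied by Favre~\cite{Fav25}.

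For endomorphisms in several variables, Gauthier, Taflin and Vigny~\cite{GTV23} proved that multiplier maps are generically finite, and Gorbovickis and Taflin~\cite{GT24} proved the independence of multipliers. These results concern generic maps and do not give properness. De Th\'elin, Dinh and Kaufmann~\cite{DDK24} proved that the periodic points of a fixed map equidistribute exponentially fast. Ingram~\cite{Ing13,Ing20} bounded the escape rate of the critical divisor from below for two special classes of regular polynomial endomorphisms, and our Proposition~\ref{prop:lyapunov} is an estimate of that type. For H\'enon maps, Cantat and Dujardin~\cite{CD26} deduced multiplier rigidity from the growth of the Lyapunov exponent.

The inequality of Milnor and Wood~\cite{Mil58,Woo71} was extended to surfaces with boundary in~\cite{EHN81}. Its application to the vertical tangent bundle of a surface bundle goes back to Morita~\cite{Mor88}; see~\cite{Bow11,Ham12} for self-intersections of sections. Our use of it is modeled on second main theorems with slowly moving targets, such as Yamanoi's~\cite{Yam04}.

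\subsection{Outline of the paper}

Section~\ref{sec:moduli} constructs $\mathcal P_d^k$ and $\Mult^{(n)}$. Section~\ref{sec:islands} contains the topological argument, and Section~\ref{sec:B} derives Theorem~\ref{thm:B} from it. In Section~\ref{sec:A}, we bound $L_f$ from below and prove Theorem~\ref{thm:A}, the Main Theorem and their corollaries.

\section{Moduli spaces and multiplier morphisms}\label{sec:moduli}

\subsection{Moduli spaces}

Let $V_i$ be the space of homogeneous maps $\A^k\to\A^k$ of degree $i$. Let $\Hom\subset V_d$ be the complement of the resultant hypersurface, and put $\Poly=\Hom\times\prod_{i<d}V_i$. These are affine varieties over $\Q$. The group $\GL_k$ acts on $\Hom$ by conjugation with finite stabilizers, and the quotient is $\mathcal M_d^{k-1}$ (see~\cite{Lev11}).

The part of degree $d-1$ of $f_{[a]}$ is $f_{d-1}+DF\cdot a$. The linear map $a\mapsto DF\cdot a$ is injective, because $DF(a)\,a=d\,F(a)$. Its images form a $\GL_k$-equivariant subbundle of $\Hom\times V_{d-1}$. Since $\Hom$ is affine and $\GL_k$ is reductive, this subbundle has an equivariant complement defined over $\Q$. We fix one, and call $f$ \emph{centered} if $(F,f_{d-1})$ lies in it.

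The centered maps form a closed $\GL_k$-invariant subvariety $\Poly^{\mathrm c}$, and the map $(a,f)\mapsto f_{[a]}$ is an isomorphism $\A^k\times\Poly^{\mathrm c}\to\Poly$. Hence the ring of functions on $\Poly$ invariant under affine conjugation is $\Q[\Poly^{\mathrm c}]^{\GL_k}$. It is finitely generated, and we define $\mathcal P_d^k$ to be its spectrum. All $\GL_k$-orbits in $\Poly^{\mathrm c}$ have the same dimension, so they are closed. The geometric points of $\mathcal P_d^k$ are therefore the affine conjugacy classes.

\subsection{Multiplier morphisms}

The $k$ equations $f^n(x)=x$ have degree $d^n$ and no solution at infinity. They define a scheme that is finite and locally free of rank $d^{kn}$ over $\Poly$. The characteristic polynomial of multiplication by $J_{f^n}$ on this scheme has $\Lambda_f^{(n)}$ as its multiset of roots. Its coefficients are thus regular functions on $\Poly$, invariant under conjugation. This defines $\Mult^{(n)}$.

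Note that $f$ induces an automorphism of the fixed scheme of $f^n$, with inverse $f^{n-1}$. So the multiplicity of a fixed point of $f^n$ is constant along its cycle.

\section{An islands theorem for periodic points}\label{sec:islands}

We write $B(r)$ for the open ball of radius $r$ about $0$ in $\C^k$, and $\D$ for the unit disk.

\subsection{Preimages of lines}

Let $Q$ be a regular polynomial endomorphism of $\C^k$ of degree $D\geq2$, and let $e\neq0$ be a regular value of its leading part $Q_D$. Let $\pi\colon\C^k\to\C^k/\C e$ be the projection. Consider the curve $X=\{\pi\circ Q=0\}$, the function $s$ on $X$ defined by $Q=se$, and the vector field $w_Q=\adj(DQ)\,e$, where $\adj$ denotes the adjugate matrix.

\begin{lemma}\label{lem:curves}
The following statements hold.
\begin{enumerate}
\item The closure of $X$ in $\PP^k$ meets the hyperplane at infinity transversally at $D^{k-1}$ points. These are the directions of the vectors $\xi$ with $Q_D(\xi)=e$, and $s$ has a pole of order $D$ at each of them.
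\item We have $w_Q(x)\neq0$ if and only if $\pi\circ Q$ is a submersion at $x$. At such a point of $X$, the vector $w_Q$ spans the tangent line, and $ds(w_Q)=J_Q$.
\item Suppose that $w_Q$ has no zero on $X$. Then $X$ is smooth and connected. A polynomial of degree $m$ that does not vanish identically on $X$ has at most $mD^{k-1}$ zeros there, counted with multiplicity. Equality holds if its leading part vanishes at none of the vectors $\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
At infinity, the homogenized equations become $\pi\circ Q_D=0$. Their differential has rank $k-1$ at each $\xi$, which gives (1). In a basis of the target containing $e$, the components of $w_Q$ are, up to nonzero constants, the maximal minors of $D(\pi\circ Q)$. Together with $DQ\cdot w_Q=J_Q\,e$, this gives (2). Finally, a projective complete intersection of positive dimension is connected, and the count in (3) follows from (1) by counting poles.
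\end{proof}

\subsection{A topological argument}

By a \emph{bundle of punctured surfaces} we mean a smooth oriented bundle of closed connected surfaces, from which one has removed an unbranched multisection of degree at least $3$.

\begin{lemma}\label{lem:MW}
Let $W$ be a compact connected oriented surface with at least two boundary circles. Let $(X_x)_{x\in W}$ be a bundle of punctured surfaces with a smooth section $\sigma$. Suppose given rays $\gamma_x\colon[0,\infty)\to X_x$ for $x\in\partial W$, smooth in $(x,t)$, such that:
\begin{itemize}
\item $\gamma_x(0)=\sigma(x)$, $\gamma_x'(0)\neq0$, and $\gamma_x(t)\neq\sigma(x)$ for $t>0$;
\item $\gamma_x(t)$ tends to a puncture as $t\to\infty$, uniformly in $x$.
\end{itemize}
Let $\mathrm{eu}$ be the Euler number of the plane bundle $(T_{\sigma(x)}X_x)_{x\in W}$ relative to the boundary section $\gamma_x'(0)$. Then $\abs{\mathrm{eu}}\leq-\chi(W)$.
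\end{lemma}

\begin{proof}
Take a punctured compact Riemann surface $X$ with a base point $o$ as model fiber, and fix a universal covering $(\D,0)\to(X,o)$. Choose local trivializations that are smooth across the punctures and send $\sigma$ to $o$. Each transition diffeomorphism has a unique lift to $\D$ fixing $0$. These lifts are quasiconformal, locally uniformly in $x$. Hence they extend to homeomorphisms of $\overline\D$ depending continuously on $x$. Their boundary values are determined by the induced automorphisms of $\pi_1(X,o)$, and so are locally constant in $x$. We obtain a bundle of closed disks over $W$, with a zero section, whose boundary is a flat circle bundle. The complement of the zero section is fiberwise homotopy equivalent both to this circle bundle and to the unit circle bundle of $(T_{\sigma(x)}X_x)$.

Lift $\gamma_x$ to a ray starting at $0$. For large $t$, the lift stays in a single horodisk above a cusp neighborhood. It converges to the base point of this horodisk, locally uniformly in $x$. The horodisk is the same for nearby $x$, so these limits form a flat section of the circle bundle over $\partial W$. The lifted rays do not return to $0$. They therefore give a homotopy, avoiding the zero section, from the section defined by $\gamma'_x(0)$ to this flat section. Thus $\mathrm{eu}$ is the Euler number of a flat circle bundle relative to a flat section on the boundary.

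It remains to apply the Milnor--Wood inequality, whose proof we recall. Let $W$ have genus $g$ and $m\geq2$ boundary circles. Lift the holonomies of standard generators $a_i,b_i,c_l$ of $\pi_1(W)$ to homeomorphisms of $\mathbb R$ commuting with integer translations. The flat section allows us to choose each $\tilde c_l$ with a fixed point, and then
\[
[\tilde a_1,\tilde b_1]\dotsm[\tilde a_g,\tilde b_g]\,\tilde c_1\dotsm\tilde c_m
\]
is the translation by $\pm\mathrm{eu}$. The translation number satisfies $\abs{\rot(uv)-\rot u-\rot v}\leq1$ and $\abs{\rot[u,v]}\leq1$, and here $\rot\tilde c_l=0$. The product above without its last factor has translation number $\pm\mathrm{eu}$, and it has $g+m-1$ factors. Hence $\abs{\mathrm{eu}}\leq g+(g+m-2)=-\chi(W)$.
\end{proof}

\subsection{Counting islands}\label{subsec:islands}

Let $f$ be a regular polynomial endomorphism of degree $d$, with leading part $F$ and admissible radius $R$. By~\eqref{eq:admissible} and induction,
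\begin{equation}\label{eq:escape}
\norm{f^n(x)}\geq R\,(3\norm x/R)^{d^n}\qquad\text{for }\norm x\geq R\text{ and }n\geq1.
\end{equation}
Fix $n,j\geq1$ such that
\[
\varepsilon:=kd^{-j}+k^2d^{kj-n}<1.
\]
In particular $j<n$. Set
\[
p=f^j,\qquad\delta=d^j,\qquad N=d^{kn},\qquad v=k(\delta-1)\delta^{k-1}<d^n.
\]
The critical values of $p$ are the zeros of the polynomial
\[
\psi(z)=c\prod_{p(y)=z}J_p(y),
\]
where preimages are counted with multiplicity. We choose $c>0$ so that $\abs\psi$ has maximum $1$ on $\overline{B(3R)}$. Rescaling shows that $\psi$ has degree $v$, and that its leading part is given by the same formula with $F^j$ in place of $p$. So this leading part is nonzero at each regular value of $F^j$.

For $b\in B(1)$, put
\[
g_b(x)=f^n(x)-x-b,\qquad\psi_b(x)=\psi(x+b).
\]
The maximum principle on lines through $0$ gives $\abs{\psi(z)}\leq\max\{1,\norm z/(3R)\}^v$. With~\eqref{eq:escape}, this yields
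\begin{equation}\label{eq:outside}
\max\{1,\abs{\psi_b}\}<\tfrac12\norm{f^n}\leq\norm{g_b}\leq\tfrac32\norm{f^n}\qquad\text{outside }B(R).
\end{equation}

\begin{proposition}\label{prop:islands}
Let $e$ be a unit vector that is a regular value of $F^n$. For almost every $b\in B(1)$, the following holds. For each $u\in\D$, the equation
\begin{equation}\label{eq:island}
g_b(x)=u\,\psi_b(x)\,e
\end{equation}
has at most $N$ solutions, all in $B(R)$. Moreover, there are at least $(1-2\varepsilon)N$ holomorphic maps $x_i\colon\D\to B(R)$, with pairwise disjoint images, such that $x_i(u)$ solves~\eqref{eq:island} for all $u\in\D$.
\end{proposition}

We first construct the bundle to which Lemma~\ref{lem:MW} will be applied. The vector $e$ is also a regular value of $F^j$, since $F^n=F^j\circ F^{n-j}$ and $F^{n-j}$ is surjective. Hence the leading part of $\psi$ is nonzero at $e$. For $z\in\C^k$, put
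\[
X_z=p^{-1}(z+\C^*e),
\]
and define $\tau\colon X_z\to\C^*$ by $p(y)=z+\tau(y)e$. This map is a finite covering away from the roots of $\tau\mapsto\psi(z+\tau e)$.

\begin{claim}\label{claim:bundle}
There is a nonzero polynomial $\phi$ on $\C^k$ of degree at most $(k-1)^2\delta^k$, invariant under translation by $\C e$, such that $w_p(y)\neq0$ whenever $\phi(p(y))\neq0$. The curves $X_z$ form a bundle of punctured surfaces over $\{\phi\psi\neq0\}$.
\end{claim}

\begin{proof}
Suppose that $w_p$ vanishes on a hypersurface $Z$. Then $\pi\circ p$ has rank at most $k-2$ along $Z$. Also $J_p=0$ on $Z$, so $p(Z)\subset\{\psi=0\}$. This is impossible, since $p$ is finite and $\pi$ is finite on $\{\psi=0\}$.

Two general linear combinations of the components of $w_p$ are therefore coprime. So $\{w_p=0\}$ is empty or lies in a variety of pure dimension $k-2$ and degree at most $(k-1)^2\delta^2$. By B\'ezout's theorem, the closure of the image of this variety under $\pi\circ p$ has total degree at most $(k-1)^2\delta^k$. It lies in a hypersurface of $\C^k/\C e$ of at most that degree, which gives $\phi$.

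By Lemma~\ref{lem:curves}, the projective closures of the curves $X_z$ form a smooth proper family of connected curves over $\{\phi\neq0\}$. Where $\psi(z)\neq0$, the $\delta^{k-1}$ points at infinity and the $\delta^k$ points of $p^{-1}(z)$ move holomorphically without collision. Ehresmann's theorem completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:islands}]
\emph{Step 1: the base curve.} Let $C$ be the fiber over $b$ of the map $\C^k\times\C\to\C^k$ given by $(x,s)\mapsto f^n(x)-x-se$. We identify $C$ with $g_b^{-1}(\C e)$. Consider the hypersurfaces
\begin{align*}
H_0&=\{s=0\}, & H_1&=\{\psi(f^n(x)-se)=0\},\\
H_2&=\{\phi(f^n(x))=0\}, & H_3&=\{\psi(f^n(x))=0\}.
\end{align*}
No irreducible factor of $\psi$ is invariant under translation by $\C e$, whereas all factors of $\phi$ are. Thus $s$, $\psi(z-se)$, $\phi(z)$ and $\psi(z)$ are pairwise coprime in $\C[z,s]$. Since $f^n$ is finite, the pairwise intersections of the $H_i$ have dimension at most $k-1$. Hence, for $b$ outside a proper algebraic set, $C$ is a regular fiber, and the sets $C\cap H_i$ are finite and pairwise disjoint. Fix such a $b\in B(1)$.

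Apply Lemma~\ref{lem:curves} to $g_b$. The function $s\colon C\to\C$ is proper of degree $N$. Its critical points are the zeros of $\det(Df^n-I)$, a polynomial of degree $k(d^n-1)$ with leading part $J_{F^n}$. The Riemann--Hurwitz formula gives
\begin{equation}\label{eq:chiC}
\chi(C)=N-k(1-d^{-n})N .
\end{equation}
The polynomial $J_p\circ f^{n-j}$ has degree $k(d^n-d^{n-j})$, and its leading part divides $J_{F^n}$. So it has exactly $k(1-\delta^{-1})N$ zeros on $C$, counted with multiplicity. They all lie in $H_3$.

On $C$ we have $f^n(x)-se=x+b$. The set $A=C\cap(H_1\cup H_2)$ is therefore the zero set of $(\phi\psi)(x+b)$ on $C$, and
\begin{equation}\label{eq:A}
\#A\leq\bigl(v+(k-1)^2\delta^k\bigr)d^{-n}N\leq k^2d^{kj-n}N .
\end{equation}

\emph{Step 2: removing the clusters.} Let $u=s/\psi_b$, a meromorphic function on the closure $\overline C$ of $C$ in $\PP^k$. Its poles are the points at infinity, as $v<d^n$, and the points of $C\cap H_1$. Its zeros are those of $s$, so it has degree $N$. Its fibers over $\D$ are the solution sets of~\eqref{eq:island}, and $\{\abs u\leq1\}\subset B(R)$ by~\eqref{eq:outside}. This proves the first assertion.

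If $\abs{u(x)}\leq1$, then $\psi_b(x)\neq0$ and $\abs{s(x)}\leq\abs{\psi_b(x)}\leq1$. Since $\norm{d\psi}\leq1/R$ on $B(2R)$ by Cauchy's estimate, we deduce that
\begin{equation}\label{eq:noroot}
\psi(x+b+\tau e)\neq0\qquad\text{if }\abs{u(x)}\leq1\text{ and }\abs\tau\leq\abs{s(x)}.
\end{equation}

Let $q$ be the number of critical points of $u$ in $\{\abs u<1\}$, counted with multiplicity. Choose $r_0<1$ such that they all lie in $\{\abs u<r_0\}$ and such that $\{\abs u=r_0\}$ avoids $A$. The surface $Y=\{\abs u\leq r_0\}$ has Euler characteristic $N-q$.

Remove from $\overline C$ the interior of $Y$, together with small disjoint open disks about the points at infinity and the points of $A\setminus Y$. Call the remaining surface $W$. By~\eqref{eq:chiC},
\begin{equation}\label{eq:chiW}
-\chi(W)\leq-\chi(C)+\chi(Y)+\#A\leq kN-q+\#A .
\end{equation}
Each component of $\{\abs u\geq r_0\}$ meets $\partial Y$ and contains a pole of $u$. So each component of $W$ has at least two boundary circles. The set $C\cap H_3$ avoids $A$, and it avoids $Y$ by~\eqref{eq:noroot}. If the disks are small, all zeros of $J_p\circ f^{n-j}$ on $C$ thus lie in the interior of $W$.

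\emph{Step 3: the section and its rays.} By Claim~\ref{claim:bundle}, $(X_{x+b})_{x\in W}$ is a bundle of punctured surfaces. Since $s\neq0$ on $W$, it has the section $\sigma(x)=f^{n-j}(x)$, and $\tau(\sigma(x))=s(x)$. The vertical tangent bundle along $\sigma$ is trivialized by $w_p\circ\sigma$. The vector field $\tau\,\partial/\partial\tau$ along $\sigma$ is the meromorphic section
\[
\zeta=\frac{s}{J_p\circ f^{n-j}}\;w_p\circ\sigma .
\]
It has no zeros on $W$, and it has $k(1-\delta^{-1})N$ poles, all interior. The Euler number relative to $\zeta|_{\partial W}$ is therefore $-k(1-\delta^{-1})N$.

For each boundary circle of $W$, we now choose a constant $\beta$ with $\operatorname{Re}\beta\neq0$ such that, for all $x$ on this circle, the spiral
\[
t\mapsto s(x)\exp(\beta t),\qquad t\geq0,
\]
avoids the roots of $\tau\mapsto\psi(x+b+\tau e)$. The leading coefficient of this polynomial in $\tau$ is a nonzero constant. Its roots thus depend continuously on $x$, and they are $O(1+\norm x)$. There are three cases.
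\begin{itemize}
\item On $\partial Y$, take $\beta=-1$. This works by~\eqref{eq:noroot}.
\item Near a point at infinity, $\abs{s(x)}$ is comparable to $\norm x^{d^n}$. So $\beta=1$ works if the disk is small.
\item At a point $a\in A\setminus Y$, the number $s(a)$ is nonzero, and it is not a root because $a\notin H_3$. For all but countably many real $\theta$, the choice $\beta=1+i\theta$ works at $a$. It then works on a small disk about $a$.
\end{itemize}
Lift each spiral by $\tau$ to a ray $\gamma_x$ in $X_{x+b}$ starting at $\sigma(x)$. Along this ray, $\abs\tau$ is strictly monotone and tends to $0$ or to $\infty$, uniformly in $x$. The rays therefore satisfy the hypotheses of Lemma~\ref{lem:MW}. Moreover $\gamma_x'(0)=\beta\zeta(x)$, and the constant $\beta$ does not affect the relative Euler number.

\emph{Step 4: conclusion.} Apply Lemma~\ref{lem:MW} to each component of $W$ and add the results. With~\eqref{eq:chiW}, we obtain
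\[
k(1-\delta^{-1})N\leq kN-q+\#A .
\]
By~\eqref{eq:A}, this gives $q\leq\varepsilon N$. The function $u$ maps each component of $\{\abs u<1\}$ properly onto $\D$, and the degrees add up to $N$. A component of degree $m\geq2$ contains at least $m-1\geq m/2$ critical points. Hence at least $N-2q$ components have degree $1$. The inverses of $u$ on these components are the maps $x_i$.
\end{proof}

\section{Multipliers and Lyapunov exponents}\label{sec:B}

\subsection{The Green function}

We normalize $dd^c$ so that $dd^c\log\abs z$ is the unit mass at $0\in\C$, and we refer to~\cite{BJ00,DS10} for the following facts. The Green function $G_f=\lim d^{-n}\log^+\norm{f^n}$ is plurisubharmonic and satisfies $G_f\circ f=d\cdot G_f$. The difference $G_f-\frac12\log(1+\norm x^2)$ extends continuously to $\PP^k$. The equilibrium measure $\mu_f=(dd^cG_f)^k$ is a probability measure carried by the bounded orbits, and
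\[
L_f=\int\log\abs{J_f}\,d\mu_f .
\]

\begin{lemma}\label{lem:green}
Let $R$ be admissible for $f$. Then all bounded orbits lie in $B(R)$, we have $\abs{J_f}\leq R^{kd}$ on $\overline{B(R)}$, and
\[
\bigl\lvert G_f(x)-\log\max\{\norm x,R\}\bigr\rvert\leq\log R\qquad\text{for all }x\in\C^k.
\]
\end{lemma}

\begin{proof}
The first statement follows from~\eqref{eq:escape}. By~\eqref{eq:admissible} and the maximum principle, $\norm f\leq R^{d+1}$ on $B(2R)$. Hence $\norm{Df}\leq R^d$ on $\overline{B(R)}$, which gives the second.

For $\norm x\geq R$, we have $\abs{\log\norm{f(x)}-d\log\norm x}\leq\log R$. Summing along the orbit gives $\abs{G_f(x)-\log\norm x}\leq\log R$. The maximum principle then gives $0\leq G_f\leq2\log R$ on $B(R)$.
\end{proof}

We also need a form of the Chern--Levine--Nirenberg inequality. We write $\osc$ for the difference between the supremum and the infimum of a function.

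\begin{lemma}\label{lem:CLN}
Let $U$ be a plurisubharmonic function on $\C^k$ such that $U-G_f$ extends continuously to $\PP^k$. Let $\ell=\log\max\{\abs Q,T\}$, where $T\geq0$ and $Q\neq0$ is a polynomial of degree at most $m$. Then
\[
\Bigl\lvert\int\ell\,(dd^cU)^k-\int\ell\,d\mu_f\Bigr\rvert\leq km\osc(U-G_f).
\]
\end{lemma}

\begin{proof}
The currents $dd^cU$ and $dd^cG_f$ extend to positive closed currents of mass $1$ on $\PP^k$ with continuous local potentials. Put $\Omega=\sum_{i=0}^{k-1}(dd^cU)^i\wedge(dd^cG_f)^{k-1-i}$. On $\PP^k$, the function $\ell$ is a difference of quasi-plurisubharmonic functions. We have $dd^c\ell=S-m[H_\infty]$, where $H_\infty$ is the hyperplane at infinity and $S$ is positive and closed of mass $m$. After integration by parts, the difference to be estimated is
\[
\int(U-G_f)\,(S-m[H_\infty])\wedge\Omega .
\]
Both $S\wedge\Omega$ and $m[H_\infty]\wedge\Omega$ are positive measures of mass $km$, and the result follows.
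\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}

Put $\alpha=d^{(kj-n)/2}$. We have $L_f^{(n)}\geq0$, and $L_f\leq kd\log R$ by Lemma~\ref{lem:green}. So we may assume that $E(n,j)<kd$, that is,
\begin{equation}\label{eq:small}
10\,nk^2(d^{-j}+\alpha)<1 .
\end{equation}
We use the notation of Subsection~\ref{subsec:islands}. Note that $\varepsilon=kd^{-j}+k^2\alpha^2\leq kd^{-j}+\alpha<1$ and $v\leq k\alpha^2d^n$. Set
\[
T=R^{-(n-1)kd},\qquad r=R^{-2nkd},\qquad\rho=R^{-\alpha d^n},\qquad\ell=\log^+\bigl(\abs{J_f}/T\bigr).
\]
On $\overline{B(R)}$, we have $0\leq\ell\leq\Gamma$, where $\Gamma=nkd\log R$.

\emph{Step 1: truncation.} For $b\in B(1)$, let $\Sigma(b)$ be the average of $\ell$ over the $N$ zeros of $g_b$, counted with multiplicity. This is a continuous function of $b$. If $f^n(x)=x$, then
\[
\prod_{i=0}^{n-1}\max\{\abs{J_f(f^i(x))},T\}\leq\max\{\abs{J_{f^n}(x)},1\}.
\]
Indeed, if one factor equals $T$, the product is at most $TR^{(n-1)kd}=1$. Taking logarithms and averaging over the fixed points of $f^n$, whose multiplicities are constant along cycles, we obtain
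\begin{equation}\label{eq:truncation}
L_f^{(n)}\geq\Sigma(0)+\log T .
\end{equation}

\emph{Step 2: moving along the islands.} Let $Z(b,e)$ be the set of solutions of~\eqref{eq:island} for $u=r$. Suppose that $(b,e)$ satisfies the conclusion of Proposition~\ref{prop:islands}. The Schwarz lemma gives $\abs{J_f(x_i(r))-J_f(x_i(0))}\leq2R^{kd}r$. Since $\log^+$ is $1$-Lipschitz,
\[
\ell(x_i(r))-\ell(x_i(0))\leq2R^{kd}r/T=2R^{-nkd}\leq\alpha .
\]
The points $x_i(0)$ are distinct zeros of $g_b$. The points $x_i(r)$ account for all but at most $2\varepsilon N$ elements of $Z(b,e)$. Therefore
\begin{equation}\label{eq:closing}
\Sigma(b)\geq\frac1N\sum_{x\in Z(b,e)}\ell(x)-\alpha-2\varepsilon\Gamma .
\end{equation}
This is a Borel condition on $(b,e)$. By Fubini's theorem, for almost every $b\in B(1)$ it holds for almost every unit vector $e$. Fix such a $b$.

\emph{Step 3: averaging over directions.} Define
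\[
U=d^{-n}\log\max\{\norm{g_b},\,r\abs{\psi_b},\,r\rho\},\qquad\nu=(dd^cU)^k .
\]
By~\eqref{eq:outside}, we have $U=d^{-n}\log\norm{g_b}$ outside $B(R)$. So $U-G_f$ extends continuously to $\PP^k$, and $\nu$ is a probability measure on $\overline{B(R)}$.

On the open set $O=\{\abs{\psi_b}>\rho\}$, the function $d^nU$ differs from $\log\max\{\norm{g_b/\psi_b},r\}$ by a pluriharmonic function. Hence $N\nu|_O$ is the pullback by $g_b/\psi_b$ of the uniform probability measure on the sphere of radius $r$. Integrating~\eqref{eq:closing} over $e$ thus gives
\begin{equation}\label{eq:average}
\Sigma(b)\geq\int\ell\,d\nu-\alpha-\bigl(2\varepsilon+\nu(\C^k\setminus O)\bigr)\Gamma .
\end{equation}

\emph{Step 4: comparison with $\mu_f$.} We claim that
\[
\frac{r\rho}{3R}\leq\frac{\exp(d^nU)}{\max\{\norm{f^n},R\}}\leq3 .
\]
Outside $B(R)$, this follows from~\eqref{eq:outside}. On $B(R)$, we have $\abs{\psi_b}\leq1$ and $\norm{g_b-f^n}\leq2R$, and it suffices to treat the cases $\norm{f^n}\geq3R$ and $\norm{f^n}<3R$ separately. Now use $d^nG_f=G_f\circ f^n$, Lemma~\ref{lem:green} and $R\geq9$. We get
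\[
\osc(U-G_f)\leq d^{-n}(\alpha d^n+2nkd+4)\log R\leq2\alpha\log R .
\]
The last inequality holds because $(2nkd+4)d^{-n}\leq3nk\alpha^2\leq\alpha$, by~\eqref{eq:small}. Since $\deg J_f\leq kd$, Lemma~\ref{lem:CLN} yields
\begin{equation}\label{eq:main-term}
\int\ell\,d\nu\geq L_f-\log T-2k^2d\,\alpha\log R .
\end{equation}

To bound $\nu(\C^k\setminus O)$, choose $z_0\in B(4R)$ with $\abs{\psi_b(z_0)}=1$, and put $U_0(x)=\log\max\{\norm{x-z_0},R\}$. Then $\osc(U_0-G_f)\leq4\log R$ by Lemma~\ref{lem:green}. The measure $(dd^cU_0)^k$ is uniform on a sphere centered at $z_0$, so the integral of $\log\abs{\psi_b}$ against it is nonnegative. Two applications of Lemma~\ref{lem:CLN} give
\[
\int\log\abs{\psi_b}\,d\nu\geq-kv(4+2\alpha)\log R\geq-5k^2\alpha^2d^n\log R .
\]
The function $\log\abs{\psi_b}$ is nonpositive on the support of $\nu$, and it is at most $-\alpha d^n\log R$ outside $O$. Hence
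\begin{equation}\label{eq:tail}
\nu(\C^k\setminus O)\leq5k^2\alpha .
\end{equation}

Finally, substitute~\eqref{eq:main-term} and~\eqref{eq:tail} into~\eqref{eq:average}, let $b\to0$, and use~\eqref{eq:truncation}. We find
\[
L_f-L_f^{(n)}\leq\bigl(2k^2d\,\alpha+\alpha+nkd\,(2kd^{-j}+2\alpha+5k^2\alpha)\bigr)\log R\leq E(n,j)\log R .
\]
This proves Theorem~\ref{thm:B}.\qed

\subsection{Endomorphisms of projective space}

We recall the formula of Bedford and Jonsson~\cite[Section~3]{BJ00}. For every regular polynomial endomorphism $f$ of degree $d$,
\begin{equation}\label{eq:BJ}
L_f=\log d+L_{f_\infty}+\int_{\C^k}G_f\;[J_f=0]\wedge(dd^cG_f)^{k-1},
\end{equation}
where $[J_f=0]$ is the current of integration on the critical divisor.

\begin{proof}[Proof of Corollary~\ref{cor:projective}]
Scale $F$ so that the maximum of $\norm F$ on the unit sphere is $\sqrt\kappa$. Then $3^d\sqrt\kappa$ is admissible for $F$, and $L_F\geq\log d+L_\varphi$ by~\eqref{eq:BJ}.

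The fixed points of $F^n$ are the origin, where the Jacobian vanishes, and $d^n-1$ points above each fixed point $x$ of $\varphi^n$. The latter have the same multiplicity as $x$, and Jacobian $d^n\det D\varphi^n(x)$. So the average in the statement is at least $L_F^{(n)}-\log d$. Now apply Theorem~\ref{thm:B} to $F$.
\end{proof}

\section{Degeneration and finiteness}\label{sec:A}

\subsection{Growth of the Lyapunov exponents}

We use~\eqref{eq:BJ} to bound $L_f$ from below. The next lemma provides enough escaping critical points.

\begin{lemma}\label{lem:critical}
Let $P$ be a regular polynomial endomorphism of $\C^k$ of degree $d$, with leading part $F$. Suppose that $P(\cdot+a)\neq F$ for all $a\in\C^k$. Then, for general $e$, the polynomial $J_P$ has at least $\frac12d^{k-1}$ zeros on $X=P^{-1}(\C^*e)$, counted with multiplicity.
\end{lemma}

\begin{proof}
Take $e$ to be a regular value of $F$ whose direction is a regular value of the map $\{P\neq0\}\to\PP^{k-1}$ induced by $P$. By Lemma~\ref{lem:curves}, $X$ is smooth, and the zeros of $J_P$ are the critical points of the proper map $s\colon X\to\C^*$. Their number is $-\chi(X)$.

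Consider a component of $X$ with $m\geq1$ ends over $\infty$ and $m'\geq1$ ends over $0$. Its closure has degree $m$, and the numbers $m$ add up to $d^{k-1}$. It contributes at least $m+m'-2$ to $-\chi(X)$. This is at least $m/2$, unless $m=m'=1$.

In that case, the closure is a line on which $s$ is a polynomial of degree $d$ with a single root $a\in P^{-1}(0)$. Then $P(a+t\xi)=t^dF(\xi)$ for all $t$, for some $\xi$ with $F(\xi)=e$. But $P^{-1}(0)$ is finite, and each set $\{\xi:P(a+\xi)=F(\xi)\}$ is a proper algebraic set. So this case does not occur for general $e$.
\end{proof}

\begin{proposition}\label{prop:lyapunov}
As $M_f\to\infty$, with the leading part of $f$ in a fixed compact subset of $\Hom(\C)$, we have $\liminf L_f/M_f\geq\frac12$.
\end{proposition}

\begin{proof}
Let $(f_\nu)$ be such a sequence of maps. We may pass to subsequences. After conjugating by translations, assume that $t_\nu=\abs{f_\nu}$ satisfies $\log t_\nu\leq M_{f_\nu}+1$. The maps $P_\nu(x)=t_\nu^{-d}f_\nu(t_\nu x)$ satisfy $\abs{P_\nu}=1$. So we may assume that they converge to a regular map $P$, with leading part $F$.

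If $P(\cdot+a)=F$, then $P_\nu(\cdot+a)-t_\nu^{1-d}a$ tends to $F$. This means that $\abs{(f_\nu)_{[t_\nu a]}}=o(t_\nu)$, contrary to our normalization. Thus Lemma~\ref{lem:critical} applies to $P$.

Let $H=\lim d^{-m}\log\norm{F^m}$ be the homogeneous Green function of $F$. When $\norm y/t_\nu$ is large, the orbit $y_m=f_\nu^m(y)$ increases in norm, and
\[
G_{f_\nu}(y)=\log\norm y+\sum_{m\geq0}d^{-m-1}\log\frac{\norm{f_\nu(y_m)}}{\norm{y_m}^d}.
\]
The logarithms in the sum are uniformly bounded. As $\nu\to\infty$ and $\norm y/t_\nu\to\infty$, each of them differs by $o(1)$ from the corresponding term for $F$. Hence $G_{f_\nu}(y)-H(y)\to0$. Taking $y=f_\nu(t_\nu x)=t_\nu^dP_\nu(x)$, we find that
\[
G_{f_\nu}(t_\nu x)-\log t_\nu\longrightarrow\tfrac1dH(P(x))
\]
locally uniformly on $\{P\neq0\}$. In the coordinate $x$, the measures $[J_{f_\nu}=0]\wedge(dd^cG_{f_\nu})^{k-1}$ therefore converge weakly on this open set to
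\[
\eta=d^{1-k}\,[J_P=0]\wedge\bigl(dd^c(H\circ P)\bigr)^{k-1}.
\]
Lyapunov exponents of endomorphisms of $\PP^{k-1}$ are positive~\cite{BD99}, and Green functions are nonnegative. So~\eqref{eq:BJ} gives
\[
\liminf L_{f_\nu}/\log t_\nu\geq\eta(\{P\neq0\}).
\]
On $\C^k\setminus\{0\}$, the current $(dd^cH)^{k-1}$ is the pullback of the equilibrium measure of $P_\infty$, which gives no mass to proper algebraic sets. Hence $d^{k-1}\eta(\{P\neq0\})$ is the number of zeros of $J_P$ on $P^{-1}(\C^*e)$ for general $e$. Lemma~\ref{lem:critical} completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}

Let $n$ satisfy~\eqref{eq:period}. Put $j=\lfloor(n-1)/(k+1)\rfloor$ and $m=j-1\geq1$. Then
\[
(k+1)j+1\leq n\leq(k+1)(m+2)\leq\tfrac92km,
\]
and hence
\[
E(n,j)\leq20\,nk^3d^{-m/2}\leq90\,k^4m\,d^{-m/2}.
\]
We claim that $d^{m/2}\geq450k^4m$, so that $E(n,j)\leq\frac15$. If $d\geq(5k)^8$, then $d^{m/2}\geq625k^4\,2^{m-1}$, which suffices. If $n\geq60k\log_2k$, then $m\geq\frac n{k+1}-2\geq38\log_2k$. In that case $d^{m/2}k^{-4}\geq2^{15m/38}$, and this is at least $450m$ since $m\geq38$.

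Suppose that Theorem~\ref{thm:A} fails. Then $L_f^{(n)}-\frac14M_f\to-\infty$ along a sequence of maps with leading parts in $\mathcal K$. In particular $M_f\to\infty$. After conjugating by translations, we have $\log\abs f\leq M_f+1$. For a large constant $c$ depending only on $\mathcal K$, the radius $c\max\{1,\abs f\}$ is admissible for $f$. Theorem~\ref{thm:B} and Proposition~\ref{prop:lyapunov} now give
\[
L_f^{(n)}\geq L_f-\tfrac15M_f-O(1)\geq\bigl(\tfrac3{10}-o(1)\bigr)M_f ,
\]
a contradiction.\qed

\subsection{Consequences of Theorem~\ref{thm:A}}

The passage from properness over $\C$ to finiteness over $\Q$ follows~\cite{Hug24}.

\begin{proof}[Proof of the Main Theorem]
Consider the $\GL_k$-equivariant morphism
\[
\Psi\colon\Poly^{\mathrm c}\to\Hom\times\A^{d^{kn}},\qquad f\mapsto\bigl(F,\Lambda_f^{(n)}\bigr).
\]
Suppose that $\Psi(f)$ stays in a compact set of complex points. Then $L_f^{(n)}$ is bounded, so $M_f$ is bounded by Theorem~\ref{thm:A}. Some translate $f_{[a]}$ thus stays in a compact subset of $\Poly(\C)$. Since centering is continuous, so does $f$. Hence $\Psi$ is proper on complex points, and it is a proper morphism over $\C$ by~\cite[Expos\'e~XII, Proposition~3.2]{SGA71}. A proper morphism of affine varieties is finite, and finiteness descends to $\Q$. So $\Psi$ is finite.

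Every element of $\Q[\mathcal P_d^k]=\Q[\Poly^{\mathrm c}]^{\GL_k}$ therefore satisfies a monic equation with coefficients in $\Q[\Hom\times\A^{d^{kn}}]$. Applying the Reynolds operator, we may take these coefficients to be $\GL_k$-invariant. Thus $\Q[\mathcal P_d^k]$ is integral over $\Q[\mathcal M_d^{k-1}\times\A^{d^{kn}}]$. It is also a finitely generated algebra, so $\Mult^{(n)}$ is finite.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:reduction}]
Since $\Psi$ is finite, each coefficient of a centered map satisfies a fixed monic equation. The coefficients of this equation are polynomials over $\Q$ in the coefficients of $F$, the inverse of its resultant, and the elementary symmetric functions of $\Lambda_f^{(n)}$. Let $S$ be the set of primes dividing a denominator in these finitely many equations.

Suppose that $f_\infty$ has potentially good reduction and that $\Lambda_f^{(n)}$ consists of integral elements. After a linear conjugation, $F$ is integral with unit resultant. Centering $f$ does not change $F$, and the equations then show that $f$ is integral.

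Conversely, suppose that $f$ is integral and that $F$ has unit resultant. Then $f_\infty$ has good reduction. Moreover $\norm{f(x)}=\norm x^d$ in the maximum norm whenever $\norm x>1$. So the periodic points are integral, and so are their Jacobians.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:height}]
By the Main Theorem, each coordinate of $[f]$ is a root of a fixed monic polynomial whose coefficients are polynomials in the coordinates of $\Mult^{(n)}([f])$. Its height is therefore bounded by an affine function of the heights of these coordinates. Finally, the elementary symmetric functions of $\Lambda_f^{(n)}$ have height $O(1+\max_\lambda h(\lambda))$.
\end{proof}

\end{document}
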